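# Dynamic $(2-\epsilon)$-Approximate Matching Needs Superpolylogarithmic Update Time under a Partial Match Hypothesis

Claude

*Autonomous unpublished manuscript*

## Abstract

A $2$-approximate matching can be maintained in constant update time. We show that, under an average-case hypothesis on partial match reporting, every constant improvement of this ratio is expensive. For all $\epsilon,\gamma>0$, no fully dynamic algorithm maintains a $(2-\epsilon)$-approximate matching of an $n$-vertex bipartite graph in amortized update time $O(n^{1/(\log\log n)^{1+\gamma}})$, even against an oblivious adversary. Under the hypothesis, the best constant ratio achievable in polylogarithmic time is therefore exactly $2$, and maintaining a matching is harder than maintaining its size.

The hypothesis is new. We prove it unconditionally for list-of-points data structures, the standard model of hashing-based search. Our main technical tool encodes records as edges so that an edge is useful only if its record nearly matches the query, while only a small fraction of the vertices is discarded.

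## 1 Introduction

In the dynamic matching problem, an $n$-vertex graph $G$ changes by edge insertions and deletions. An algorithm must keep an *$\alpha$-approximate* matching, one with at least $\mu(G)/\alpha$ edges, where $\mu(G)$ is the maximum matching size. The *value version* asks only for an estimate of $\mu(G)$.

Onak and Rubinfeld [OR10] achieved a constant ratio in polylogarithmic update time. Baswana, Gupta and Sen [BGS11] reached ratio $2$, and Solomon [Sol16] reduced the update time for this ratio to a constant. The following question has been open since.

**Question 1.1.** *Can a $(2-\epsilon)$-approximate matching be maintained in polylogarithmic update time, for some constant $\epsilon>0$?*

Its most ambitious form, with ratio $1+\epsilon$, is the question that motivates the work of Bhattacharya, Kiss and Saranurak [BKS23].

All published algorithms that keep a matching with a constant ratio below $2$ are much slower. Update time $O(n^{\delta})$ gives ratio $2-\Omega_\delta(1)$ [BLM20], and time $O(\sqrt n)$ gives $3/2+\epsilon$ [BS16]. For ratio $1+\epsilon$, the $O(n)$ bound of [GP13] was improved to $n/2^{\Omega(\sqrt{\log n})}$ in bipartite graphs [Liu24], and to bounds that depend on the density of ordered Ruzsa–Szemerédi graphs [BG24, AKK25]. More is known for the value version. There, ratio $1.71$ is possible in polylogarithmic time in bipartite graphs [Beh23, BKSW23], and ratio $1+\epsilon$ in time $n^{1-\Omega_\epsilon(1)}$ [BKS23].

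Conditional lower bounds are known for exact matching [HKNS15] and for polynomially small $\epsilon$ [Liu24]. We know of no published lower bound that excludes polylogarithmic time for any constant ratio. We give a conditional one for every constant ratio below $2$.

**Theorem 1.2.** *Assume Hypothesis 1.3 below, and let $\epsilon,\gamma\in(0,1)$ be constants. No randomized algorithm maintains a $(2-\epsilon)$-approximate matching of a fully dynamic bipartite graph in amortized update time*
$$O\big(n^{1/(\log\log n)^{1+\gamma}}\big).$$
*This holds against an oblivious adversary. It also holds if the matching is given only through an oracle that returns the mate of a vertex within the same time bound.*

Thus the hypothesis answers Question 1.1, and with it the $(1+\epsilon)$ question, in the negative. Together with [Beh23, BKSW23], it separates the problem from its value version. By [BLM20], no single polynomial lower bound can hold for all $\epsilon$.

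**The hypothesis.** Fix integers $k$ and $\ell$, with $k$ divisible by $4$. A *literal* is a pair $(j,b)\in\Sigma=[\ell]\times\{0,1\}$. A *record* has $k$ fields. Half of them, in arbitrary positions, hold a string in $\{0,1\}^\ell$, and the other half hold a literal. A string *accepts* $(j,b)$ if its $j$-th bit is $b$. A literal accepts only itself. A *query* is a tuple $q\in\Sigma^k$, and a record *matches* $q$ if its $i$-th field accepts $q_i$ for every $i$.

A data structure receives $N$ independent uniformly random records, and then one uniformly random query. Each record matches with probability $\pi=(4\ell)^{-k/2}$, so the expected output size is $\pi N$. Call $(k,\ell,N)$ *admissible* if
$$\log k\le \ell\le(\log k)^2\qquad\text{and}\qquad k\ell/4\le\log N\le k\ell/3 .$$
The upper bound on $N$ makes the database polynomially smaller than the number of possible records.

Grouping the records by their literal fields gives near-linear preprocessing and query time $2^{O(k)}\pi N$. The hypothesis says that some overhead exponential in $k$ is necessary.

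**Hypothesis 1.3 (Partial match reporting).** *There is a constant $\delta>0$ such that no randomized word-RAM data structure has all of the following properties for infinitely many admissible triples. All four bounds are in expectation.*

1. *Its setup, run before the records are seen, takes time at most $N^{1.1}$.*
2. *It preprocesses the records in time at most $2^{\delta k}N$.*
3. *It answers the query in time at most $2^{\delta k}\pi N$.*
4. *It reports at least $\pi N/2$ matching records.*

This is a distribution of inputs for the subset query problem, also called online orthogonal vectors (see [GGKS26]). Once the literal fields are fixed, what remains is partial match retrieval on random strings, studied by Rivest [Riv76].

The hypothesis does not assert that any known exponent is optimal. A modest polynomial speedup, such as those recently found for 3SUM and APSP [AV26], would not refute it. As evidence, we prove it in the list-of-points model of [ALRW17]. This model covers data-independent hashing and filtering, and has been used for related lower bounds [AK20, AJW25].

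**Theorem 1.4.** *Hypothesis 1.3 holds with $\delta=10^{-5}$ for list-of-points data structures, even with unlimited setup time.*

**Scope.** We do not know how to derive Hypothesis 1.3 from SETH or another established conjecture. The reduction reads the edges of the matching, so it gives no lower bound for the value version.

**Closest earlier work.** Assadi, Jiang and Xiang [AJX26a, AJX26b] proved that ratio $2$ is optimal for single-pass semi-streaming algorithms. We use their *blueprints* as a black box, and our graph follows the outline of their blueprint expansion. Coloring vertices by a modular inner product comes from the Ruzsa–Szemerédi graphs of [FLN+02, GKK12]. Those constructions hide edges from an algorithm with little memory. Our contribution is to hide them from an algorithm that stores the whole graph but has little time.

**Organization.** Section 2 explains the ideas, and Section 3 fixes notation and parameters. Section 4 gives the two encodings of a record, and Section 5 builds the hard graph from them. Section 6 turns a dynamic algorithm into a data structure that reports near matches. Section 7 passes to exact matches and completes the proof of Theorem 1.2. Appendix A proves Theorem 1.4.

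## 2 Technical Overview

### Ingredient I: Blueprints Reduce Ratio 2 to Hiding Edges

Consider a bipartite graph with $\nu$ vertices per side, divided into equal color classes. A blueprint pairs up about two thirds of the classes. Edges come in $P$ levels and are of two kinds. *Ordinary* edges always touch an unpaired class. *Special* edges contain a nearly perfect matching between any two paired classes.

Attach a pendant edge to every vertex of an unpaired class. The maximum matching now has about $\frac43\nu$ edges. The vertices of the unpaired classes, about $\frac23\nu$ in total, cover all edges that are not special. So any algorithm with ratio below $2$ must output $\Omega(\nu)$ special edges.

### Ingredient II: Special Edges That Are Hard to Find

In the streaming constructions, an edge is a translation by a vector $\psi$. It is special if $\psi$ has a large inner product with a vector $\phi$ that is revealed later. There are far fewer translations than vertices, so a dynamic algorithm can group the edges by $\psi$ and test each group. We need more kinds of edges than there are vertices.

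We let every edge encode a record. Its translation encodes only the literal fields. The much longer string fields are stored at its endpoints. Each vertex carries $k/2$ strings, of which about $k/4$ come from the record.

We would like to discard every vertex whose strings reject the query. That would discard almost all vertices, and the blueprint can spare only a small fraction. Instead we discard the few vertices whose *number* of accepting strings is far from $k/4$.

This suffices because of how the other $k/4$ strings are chosen: they *reject* the literals stored in the record. Suppose the inner product shows that the query agrees with those literals. Then half of the strings at an endpoint reject the query. If the endpoint has a typical number of accepting strings, nearly all strings in the other half must accept. Hence special edges come only from records that nearly match.

The strings at a vertex are evaluations of one low-degree polynomial. This keeps the number of vertices well below the number of possible records, as the hypothesis requires.

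### Result: The Lower Bound

We run the $P$ levels on separate time scales. Each level has its own database, which is queried many times. After each of these queries, we insert, query and delete the database of the next level.

The parameters satisfy $k_1\gg\dots\gg k_P$. As a result, everything that happens after a level-$p$ query takes only $\nu\cdot2^{o(k_p)}$ updates. A fast algorithm must find many special edges of some level $p$ within this time, which contradicts the hypothesis at that level.

## 3 Notation and Preliminaries

Logarithms are to base $2$. For a tuple $x$, we write $x_{<p}=(x_1,\dots,x_{p-1})$, and $\circ$ denotes concatenation.

**Dynamic algorithms.** The algorithm starts from an empty graph on $n$ vertices. An *operation* is an insertion, a deletion or a mate query. The answers given between two consecutive updates must describe one matching of the current graph.

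The algorithm is $\alpha$-approximate with amortized time $T(n)$ if two conditions hold on every fixed sequence of $U$ operations. Each such matching has expected size at least $\mu(G)/\alpha$, and the expected total time is $O((n+U)T(n))$. Algorithms that keep an explicit matching are a special case.

**Blueprints.** The following is called a proper blueprint in [AJX26b].

**Definition 3.1.** A *blueprint* with parameters $P,C$ is a matching $\mathcal E$ between two copies of $\mathbb Z_C^P$, the left and right *colors*, together with a partition $\mathcal E=\mathcal E_1\sqcup\dots\sqcup\mathcal E_P$. It must satisfy the *ban constraint*: for all $(x,y)\in\mathcal E_p$ and $w\in\mathbb Z_C^{P-p+1}$, the left color $x_{<p}\circ w$ or the right color $y_{<p}\circ w$ is unmatched in $\mathcal E$. Its *value* is $\mathrm{val}=|\mathcal E|/C^P$.

**Theorem 3.2** ([AJX26b, Theorem 3]). *There is a sequence of blueprints whose values tend to $2/3$.*

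**Constants.** Fix $\epsilon,\gamma\in(0,1)$ and write $1/(2-\epsilon)=1/2+\xi$. By Theorem 3.2, we can fix a blueprint with
$$(1/2+\xi)(2-\mathrm{val})-(2-2\,\mathrm{val})\ge\xi, \tag{1}$$
since the left side equals $4\xi/3$ at $\mathrm{val}=2/3$. Set $\beta=\xi/(20P)$ and $\eta=\beta/(4CP)$. Let $\Delta$ be an integer constant that is sufficiently large in terms of $\beta$.

**Growing parameters.** All asymptotics refer to an integer $\lambda\to\infty$. For each *level* $p\in[P]$, let $\ell_p$ be the least power of two that is at least $\lambda^{1+\gamma p/(P+1)}$. Set
$$D=3\cdot2^\lambda,\qquad k_p=10\cdot 2^\lambda/\ell_p,\qquad \pi_p=(4\ell_p)^{-k_p/2},\qquad \tau=(\log\lambda)^{-3/2}.$$
Then $D=0.3\,k_p\ell_p$ and $\log\ell_p=\Theta(\log\lambda)$. For large $\lambda$, the number $k_p$ is divisible by $4$ and $\log k_p\le\ell_p\le(\log k_p)^2$. Moreover,
$$k_1\lambda^{1+o(1)}=o(D),\qquad k_{p+1}\log\lambda=o(k_p),\qquad D/\lambda^{1+\gamma}=o(k_P). \tag{2}$$
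A level-$p$ record *nearly matches* a query if at most $14\tau k_p$ of its fields reject it.

**Standard tools.** We use the inequalities of Chebyshev, Hoeffding and Pinsker. We also use König's theorem that a bipartite multigraph of maximum degree $d$ is a union of $d$ matchings.

## 4 Two Encodings of a Record

Throughout this section we fix a level, drop the index $p$, and write $s=\tau k$.

### 4.1 Literal Fields as a Vector

We first test the literal fields with an inner product. The proof uses the standard Chebyshev approximation of the AND function [NS94].

**Lemma 4.1.** *There are an integer $K$ with $k\le K\le k\lambda^{o(1)}$, a vector $\phi(q)\in\{\pm1\}^K$ for each query $q$, and a vector $\psi(B)\in\mathbb Z^K$ for each record $B$, such that:*

1. *If all literal fields of $B$ accept $q$, then $|\langle\psi(B),\phi(q)\rangle-K|\le\eta K$.*
2. *If at least $s$ literal fields of $B$ reject $q$, then $|\langle\psi(B),\phi(q)\rangle|\le\eta K$.*

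*The vector $\psi(B)$ depends only on the positions and contents of the literal fields. All the vectors can be tabulated in expected time $2^{O(k\log\lambda)}$.*

*Proof.* Let $g=\lceil\tau^{-1/2}\ln(8/\eta)\rceil$, so that $g\to\infty$ and $g=o(\log\lambda)$. Let $\mathrm{Ch}_g$ be the Chebyshev polynomial of degree $g$, and put
$$\Pi(a)=\frac{\mathrm{Ch}_g(a/(1-\tau))}{\mathrm{Ch}_g(1/(1-\tau))}=\sum_{j=0}^g c_ja^j .$$
The denominator is at least $\frac12(1+\sqrt{2\tau})^g\ge4/\eta$. Hence $\Pi(1)=1$, and $|\Pi|\le\eta/4$ on $[0,1-\tau]$. The coefficients of $\mathrm{Ch}_g$ are at most $3^g$ in absolute value, so $|c_j|\le6^g$.

We generate the $K$ coordinates independently. For one coordinate, choose $j\in\{0,\dots,g\}$, fields $i_1,\dots,i_j\in[k]$, and a function $\sigma:\Sigma^j\to\{\pm1\}$, all uniformly and with the fields independent.

- The coordinate of $\phi(q)$ is $\sigma(q_{i_1},\dots,q_{i_j})$.
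- The coordinate of $\psi(B)$ is $0$ if one of the chosen fields of $B$ is a string. Otherwise it is $\sigma(B_{i_1},\dots,B_{i_j})$ times the integer nearest to $(g+1)2^jc_j$.

Suppose a fraction $a$ of the literal fields of $B$ accept $q$. Given $j$, the chosen fields are all accepting literals with probability $(a/2)^j$. In every other case, the product of the two coordinates has mean zero. So the expected product is within $1/(g+1)\le\eta/4$ of $\Pi(a)$. Case 1 has $a=1$, and case 2 has $a\le1-\tau$.

Each product is at most $2^{O(g)}=\lambda^{o(1)}$ in absolute value. There are at most $(2\ell+1)^{2k}$ pairs to consider. By Hoeffding's inequality, $K=2^{O(g)}k\log\ell$ coordinates make every average deviate by at most $\eta/2$, with probability at least $1/2$. We check all pairs and repeat if necessary. ∎

### 4.2 String Fields as Two Signatures

Split the $k$ fields into a left half and a right half. Identify $\{0,1\}^\ell$ with the finite field $\mathbb F_{2^\ell}$, and fix distinct elements $\alpha_1,\dots,\alpha_k$ of it.

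A *signature* for a half $H$ is a pair $(u,f)$. Here $u\in\{0,1\}^D$ is read as a polynomial of degree less than $0.3k$ over $\mathbb F_{2^\ell}$, and $f\in\{0,1\}^H$ is a vector of *flags*. For $i\in H$, the string $S_i$ of the signature is $u(\alpha_i)$ if $f_i=0$, and the bitwise complement of $u(\alpha_i)$ otherwise. The *hit set* of the signature on a query $q$ is
$$\{i\in H: S_i\text{ accepts }q_i\}.$$

A subset of $H$ is *typical* if its size is within $s$ of $k/4$. A signature is *typical for $q$* if its hit set is typical. For fixed $u$ and $q$, flags and hit sets correspond bijectively. Since $\tau^2k\to\infty$, a $1-o(1)$ fraction of the signatures is typical for $q$.

A record is *balanced* if, in each half, its string fields form a typical set. A random record is balanced with probability $1-o(1)$. We give a balanced record $B$ one signature for each half, by two independent runs of the following procedure.

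> **Algorithm 1: Signature of $B$ for a half $H$.** Let $F\subseteq H$ be the set of string fields of $B$ in $H$.
>
> 1. Draw a uniformly random typical subset of $H$ and keep only its size. Let $I$ be a uniformly random subset of $H$ of this size that contains $F$ or is contained in $F$.
> 2. Choose $f_i$ uniformly for each $i\in F$.
> 3. Choose $u$ uniformly subject to the following constraint for each $i\in F$. The string $S_i$ equals $B_i$ if $i\in I$, and the complement of $B_i$ otherwise.
> 4. For each $i\in H\setminus F$, choose $f_i$ so that $S_i$ accepts the literal $B_i$ if and only if $i\in I$.

Step 3 is an interpolation, which is possible because $|F|\le k/4+s\le0.3k$. The set $I$ is the intended hit set. Note that $I$ and $F$ differ in at most $2s$ elements.

**Lemma 4.2.** *Fix a query $q$.*

1. *For a random balanced record, the polynomials of its two signatures are independent and uniform.*
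2. *For a random balanced record conditioned on matching $q$, each signature is uniform among the signatures that are typical for $q$.*
3. *Let $B$ be any balanced record. If fewer than $s$ of its literal fields reject $q$, and both its signatures are typical for $q$, then $B$ nearly matches $q$.*

*Proof.* For part 1, condition on $F$ and $I$ in both halves. The values prescribed in step 3 are independent and uniform, and hence so are the two polynomials.

For part 2, conditioning on a match fixes one bit of each string $B_i$. The value prescribed for $u(\alpha_i)$ is $B_i$ or its complement, according to the fair coin $f_i$. It is therefore still uniform, and $u$ is uniform and independent of $I$.

The probability of a match does not depend on $F$, so $F$ is still uniform given its size. By step 1, $I$ is then a uniformly random typical set. Since $B$ matches $q$, the hit set is exactly $I$. The bijection between flags and hit sets finishes this part.

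For part 3, consider one half. Let $V_1$ be its set of rejecting string fields and $V_0$ its set of rejecting literal fields. By steps 3 and 4, the hit set is contained in $(I\setminus V_1)\cup(F\setminus I)\cup V_0$. Also $|I\cap V_1|\ge|V_1|-|F\setminus I|$. As the hit set is typical,
$$k/4-s\le|I|-|V_1|+2|F\setminus I|+|V_0|\le k/4+5s-|V_1|+|V_0| .$$
So $|V_0|+|V_1|\le6s+2|V_0|$. Summing over both halves, at most $14s$ fields reject. ∎

## 5 The Hard Graph

The graph depends on one query $q^p$ and one database for each level $p$. The edges of level $p$ will depend only on the database of that level and on $q^1,\dots,q^{p-1}$. Let $K_p,\phi_p,\psi_p$ be given by Lemma 4.1 at level $p$.

### 5.1 Vertices and Colors

The graph has sides $L$ and $R$. On each side there is one vertex for every choice of the following data:

- a *position* $z=(z_{p,j})_{1\le p\le j\le P}$, where $z_{p,j}\in(\mathbb Z_{CK_p})^{K_p}$;
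- a string $u\in\{0,1\}^D$;
- flags $f^p\in\{0,1\}^{k_p/2}$ for each level $p$.

The *level-$p$ signature* of the vertex is $(u,f^p)$. It refers to the left half of the fields for a vertex of $L$, and to the right half for a vertex of $R$. All levels share the string $u$.

Let $\nu=|L|=|R|$. Positions and flags take $k_1\lambda^{1+o(1)}$ bits, so (2) gives
$$\log\nu=(1+o(1))D. \tag{3}$$
Every vertex of $L\cup R$ also has a private partner, used only for pendant edges. The total number of vertices is $n=4\nu$, and the graph will be bipartite.

Given the queries, define the *phases* of a vertex by
$$\theta_{p,j}=\langle z_{p,j},\phi_p(q^p)\rangle\bmod CK_p\qquad(p\le j).$$
Its *color* is the element of $\mathbb Z_C^P$ with coordinates
$$\mathrm{col}_j=\sum_{p\le j}\lfloor\theta_{p,j}/K_p\rfloor\bmod C .$$
The prefix $\mathrm{col}_{<p}$ depends only on the position and on $q^1,\dots,q^{p-1}$.

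The vectors $\phi_p$ have entries $\pm1$, so the phases of a random vertex are independent and uniform. In particular, each color class has exactly $\nu_0=\nu/C^P$ vertices on each side.

A position is *safe at level $p$* if, for every $j\ge p$, the residue of $\theta_{p,j}$ modulo $K_p$ lies in $[C\eta K_p,(1-C\eta)K_p]$. These residues are independent of the color. Within any color class, the fraction of positions that are unsafe at level $p$ is at most $3CP\eta=3\beta/4$.

A vertex is *good* if, at every level $p$, its position is safe and its signature is typical for $q^p$. At most $P\beta\nu$ vertices on each side are not good.

### 5.2 Edges

The database of level $p$ consists of
$$N_p=\lceil4C^P\Delta\,\nu/\pi_p\rceil$$
independent random records. If $\mathcal E_p$ is nonempty, each balanced record independently produces one edge, as follows.

> **Algorithm 2: The edge of a balanced level-$p$ record $B$.**
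>
> 1. Choose $(x,y)\in\mathcal E_p$ uniformly. Let $t_j\in\{0,\dots,C-1\}$ represent $y_j-x_j$.
> 2. Choose the left position $z$ uniformly subject to $\mathrm{col}_{<p}=x_{<p}$.
> 3. Obtain the right position from $z$ by two changes.
>    - For each $j<p$, add $t_jK_j$ times the first entry of $\phi_j(q^j)$ to the first entry of $z_{j,j}$.
>    - For each $j\ge p$, add $t_j\psi_p(B)$ to $z_{p,j}$.
> 4. Give the two endpoints the level-$p$ signatures produced by Algorithm 1. Choose their flags at the other levels uniformly.

The first change in step 3 adds exactly $t_jK_j$ to $\theta_{j,j}$. So it shifts $\mathrm{col}_j$ by $t_j$ and leaves the other coordinates of the color unchanged. The same operation lets us implement step 2 by correcting a uniformly random position. Given the tables of Lemma 4.1, Algorithm 2 takes expected time $\mathrm{poly}(D)$.

Finally, every vertex whose color is unmatched in the blueprint is joined to its private partner. Call the resulting graph $G$. Several records may produce the same edge, which then appears once.

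**Lemma 5.1.** *Suppose the left position of the edge of $B$ is safe at level $p$.*

1. *If all literal fields of $B$ accept $q^p$, the right color equals the left color plus $y-x$.*
2. *If at least $\tau k_p$ literal fields of $B$ reject $q^p$, the two colors are $x_{<p}\circ w$ and $y_{<p}\circ w$ for some $w$.*

*Proof.* The prefixes of the two colors are $x_{<p}$ and $y_{<p}$. For $j\ge p$, the only phase that changes and contributes to $\mathrm{col}_j$ is $\theta_{p,j}$. It changes by $t_j\langle\psi_p(B),\phi_p(q^p)\rangle$.

By Lemma 4.1, this change is within $(C-1)\eta K_p$ of $t_jK_p$ in case 1, and of $0$ in case 2. Since the position is safe, $\lfloor\theta_{p,j}/K_p\rfloor$ changes modulo $C$ by exactly $t_j$ or $0$, respectively. ∎

### 5.3 Every Good Approximation Finds Near Matches

Fix the queries. Let $X$ be the set of vertices of $L\cup R$ that are not good or whose color is unmatched. Then
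$$|X|\le(2-2\,\mathrm{val}+2P\beta)\nu. \tag{4}$$

**Lemma 5.2.** *Every edge of $G$ with no endpoint in $X$ is produced by a record that nearly matches the query of its level.*

*Proof.* Pendant edges touch $X$, so the edge is produced by a record $B$ of some level $p$. Both its endpoints are good and have matched colors. By the ban constraint and Lemma 5.1(2), fewer than $\tau k_p$ literal fields of $B$ reject $q^p$. Now apply Lemma 4.2(3). ∎

**Lemma 5.3.** $\mathbb E[\mu(G)]\ge(2-\mathrm{val}-5\beta)\nu$.

*Proof.* Fix a blueprint edge $(x,y)\in\mathcal E_p$. Call a level-$p$ record *useful* if all of the following hold:

- it is balanced and matches $q^p$;
- it chooses $(x,y)$ in step 1 of Algorithm 2;
- its left position has color $x$ and is safe at level $p$.

By Lemma 5.1(1), the edge of a useful record joins color $x$ to color $y$. A record is useful with probability at least $\pi_pC^{-2P}/3$. The expected number of useful records is thus at least $\frac43\Delta\nu_0$, and with probability $1-o(1)$ there are at least $\Delta\nu_0$. Condition on the set of useful indices, and keep the first $\Delta\nu_0$. Their edges are independent and identically distributed.

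We claim that any fixed vertex is an endpoint of such an edge with probability at most $(1+\beta)/\nu_0$. The left position is uniform on a set containing at least a $(1-3\beta/4)C^{-P}$ fraction of all positions. It is independent of the record and its signatures. Given the record, the right position is a fixed translate of the left one. By Lemma 4.2(2), the remaining data of each endpoint is uniform on a $1-o(1)$ fraction of its possible values. The claim follows because $(1+o(1))/(1-3\beta/4)\le1+\beta$.

Now fix one of the edges and one of its endpoints. The number of other edges at this endpoint is binomial with mean at most $(1+\beta)\Delta$. As $\Delta$ is large, Chebyshev's inequality shows that the endpoint has degree above $(1+2\beta)\Delta$ with probability at most $\beta$.

Delete all edges at vertices of degree above $(1+2\beta)\Delta$. In expectation, at least $(1-2\beta)\Delta\nu_0$ edges remain, counted with multiplicity. By König's theorem, they contain a matching of expected size at least $(1-4\beta)\nu_0$.

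The matchings for different blueprint edges are vertex-disjoint. They also avoid the $2(1-\mathrm{val})\nu$ pendant edges. Adding the sizes proves the lemma. ∎

**Corollary 5.4.** *Let $M$ be a random matching of $G$ with $\mathbb E|M|\ge(1/2+\xi)\,\mathbb E[\mu(G)]$. In expectation, at least $\xi\nu/2$ edges of $M$ are produced by records that nearly match the query of their level.*

*Proof.* At most $|X|$ edges of $M$ touch $X$. By (1), (4) and Lemma 5.3, the expected number of other edges is at least $(\xi-5\beta-2P\beta)\nu\ge\xi\nu/2$. Lemma 5.2 applies to each of them. ∎

## 6 From Dynamic Matching to Near Matches

**Theorem 6.1.** *Suppose there is a $(2-\epsilon)$-approximate dynamic algorithm for bipartite graphs with amortized time $T(n)=O(n^{1/(\log\log n)^{1+\gamma}})$. Then there is a level $p$ such that the following holds for infinitely many $\lambda$. The triple $(k,\ell,N)=(k_p,\ell_p,N_p)$ is admissible, and it has a data structure with these expected guarantees:*

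- *setup time $N^{1+o(1)}$;*
- *preprocessing time $2^{o(k)}N$;*
- *query time $2^{o(k)}\pi N$;*
- *$\Omega(\pi N)$ distinct reported records that nearly match the query.*

### Proof of Theorem 6.1

By (2) and (3), $\log N_p=(1+o(1))D=(0.3+o(1))k_p\ell_p$. So all $P$ triples are admissible for large $\lambda$. Also $\log\log n=\lambda+O(1)$, so (2) gives
$$T(n)\cdot\mathrm{poly}(D)=2^{o(k_P)}. \tag{5}$$

**The operation sequence.** Set $U_{P+1}=8\nu$. For $p=P,\dots,1$, set
$$Q_p=\lceil N_p/U_{p+1}\rceil,\qquad U_p=2N_p+Q_pU_{p+1}.$$
We give the dynamic algorithm the operations generated by $\mathrm{Run}(1)$.

> **Algorithm 3: $\mathrm{Run}(p)$.**
>
> If $p\le P$:
> 1. Draw $N_p$ random records and insert their edges, using the current $q^1,\dots,q^{p-1}$.
> 2. Repeat $Q_p$ times: draw a random query $q^p$ and call $\mathrm{Run}(p+1)$.
> 3. Remove the records of step 1 and their edges.
>
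> If $p=P+1$: insert the pendant edges, ask for the mate of every vertex, and delete the pendant edges.

A dictionary stores, for each vertex pair, the current records of each level that produce it. The pair is an edge as long as some such record exists. Generating the sequence costs $\mathrm{poly}(D)$ time per record or operation. The sequence does not depend on the algorithm's answers.

A call of $\mathrm{Run}(p)$ makes at most $U_p$ operations. We have $U_p\le3N_p+U_{p+1}$ and $N_p=\nu\,2^{O(k_p\log\lambda)}$. With (2), this gives
$$U_{p+1}=\nu\,2^{o(k_p)},\qquad U_p=N_p\,2^{o(k_p)},\qquad U_1=N_p^{1+o(1)}. \tag{6}$$

We also have $U_p\le3Q_pU_{p+1}$, and hence $U_1\le3^P\,Q_1\cdots Q_{p-1}\,U_p$. There are $Q_1\cdots Q_{p-1}$ calls of $\mathrm{Run}(p)$, and the algorithm's expected total time is $O(U_1T(n))$. Therefore, for every $p\le P+1$,
$$\text{a uniformly random call of }\mathrm{Run}(p)\text{ takes expected time }U_p\,T(n)\,\mathrm{poly}(D). \tag{7}$$

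**Choosing the level.** A *leaf* is a call of $\mathrm{Run}(P+1)$. At each leaf, conditioned on the current queries, the graph is distributed as in Section 5. So Corollary 5.4 applies to the algorithm's matching.

Choose a leaf uniformly at random. For some level $p$, in expectation at least $\xi\nu/(2P)$ matched edges at this leaf are produced by level-$p$ records that nearly match $q^p$. Distinct edges come from distinct records. Fix a level $p$ that works for infinitely many $\lambda$.

**The data structure.**

- *Setup.* Build the tables of Lemma 4.1 and the finite fields. Choose a random leaf. Simulate the sequence up to the start of the call of $\mathrm{Run}(p)$ that contains this leaf.
- *Preprocessing.* Use the input records in step 1 of this call. Continue up to the moment when the query $q^p$ of the chosen leaf is to be drawn.
- *Query.* Use the input query as $q^p$, and continue until the mate queries of the leaf are answered. For each matched pair, scan its level-$p$ records and report those that nearly match.

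The inputs are uniformly random, so the simulation has the same distribution as Algorithm 3. The structure therefore reports $\Omega(\nu)=\Omega(\pi_pN_p)$ near matches in expectation.

The calls of $\mathrm{Run}(p)$ and $\mathrm{Run}(p+1)$ that contain the leaf are uniformly random. The stated time bounds follow from (5), (6) and (7), apart from the cost of the final scan.

For the scan, condition on the queries. By Lemma 4.2(1), each level-$p$ record independently produces a given pair with probability at most $2^{-2D}$. So some pair has at least $j$ such records with probability at most
$$\nu^2(N_p2^{-2D})^j\le2^{(2.1-0.9j)D}.$$
The maximum number of records per pair thus has expectation $O(1)$, and the scan takes expected time $\nu\,\mathrm{poly}(D)$. ∎

## 7 From Near Matches to Matches

The data structure of Theorem 6.1 finds only some near matches, and it might avoid the exact ones. We remove both defects by randomizing its input.

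**Lemma 7.1.** *The data structure of Theorem 6.1 can be converted into one that reports at least $0.9\pi N$ matching records in expectation. The expected setup, preprocessing and query times grow by a factor $2^{o(k)}$.*

*Proof.* We apply three transformations. Each maps uniformly random inputs to uniformly random inputs, so the expected time bounds carry over.

**Step 1: Exact matches.** Replace each record $B$ by a noisy copy $B'$. In $B'$, each field is independently resampled with probability $\tau$: a string by a uniform string, and a literal by a uniform literal. Run the structure on the copies. Among the reported indices, output those whose original record matches.

The pair $(B,B')$ is exchangeable. Hence, given everything the structure sees, $B$ is distributed as a noisy copy of $B'$. Suppose $B'$ nearly matches. Then $B$ matches if exactly the rejecting fields are resampled and their new values all accept. This has probability at least
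$$\Big(\frac{\tau}{2\ell}\Big)^{14\tau k}(1-\tau)^k=2^{-o(k)},$$
because $\tau\log(2\ell/\tau)=O(1/\sqrt{\log\lambda})$. So the new structure reports at least $\kappa\pi N$ matches in expectation, for a known $\kappa=2^{-o(k)}$.

**Step 2: Symmetry.** Randomly permute the indices of the records. Then apply one random symmetry to all records and to the query. The symmetry permutes the fields and, within each field, permutes the $\ell$ positions and flips the bit values at a set of positions.

These symmetries preserve matching, and they act transitively on the pairs $(B,q)$ in which $B$ matches $q$. So there is a number $\kappa'\ge\kappa$ with the following property. Fix any index $i$, record $B_i$ and query matched by $B_i$, and let the other records be random. Then $i$ is reported with probability exactly $\kappa'$.

**Step 3: Repetition.** Let $\rho=\kappa/10$. A *trial* keeps each record independently with probability $\rho$, and replaces it by a fresh random record otherwise. It builds the structure of Step 2 on the result, and outputs the reported records that were kept. We run $\lceil6/(\rho\kappa)\rceil=2^{o(k)}$ independent trials and take the union of their outputs.

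Fix $i$, $B_i$ and a query that $B_i$ matches. Let $h\in[0,1]$ be the probability that the structure of Step 2 reports $i$, as a function of the other records. Its mean is $\kappa'$.

Given that $B_i$ is kept, a trial reports it with probability $\mathrm T_\rho h$, where $\mathrm T_\rho$ is the noise operator on the product space of the other records. This function has mean $\kappa'$. By the orthogonal decomposition on product spaces [OD14, Chapter 8], its variance is at most $\rho^2\,\mathrm{Var}(h)\le\rho^2$.

By Chebyshev's inequality, $\mathrm T_\rho h\ge\kappa/2$ with probability at least $0.96$ over the other records. In that case, all trials miss $i$ with probability at most
$$(1-\rho\kappa/2)^{6/(\rho\kappa)}\le e^{-3}.$$
Hence $i$ is reported with probability at least $0.9$. ∎

**Proof of Theorem 1.2.** Suppose such a dynamic algorithm exists. Theorem 6.1 and Lemma 7.1 give a data structure for infinitely many admissible triples. It has setup time $N^{1+o(1)}$, preprocessing time $2^{o(k)}N$ and query time $2^{o(k)}\pi N$. It reports at least $0.9\pi N$ matches in expectation. This contradicts Hypothesis 1.3 for every $\delta>0$. ∎

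## A The Hypothesis for List-of-Points Data Structures

A *list-of-points* data structure fixes, before seeing the input, sets $A_1,A_2,\dots$ of possible records and a set of indices $\Lambda(q)$ for each query $q$. These choices may be random. List $j$ stores the input records that lie in $A_j$, and the preprocessing cost is the total length of the lists. A query scans the lists indexed by $\Lambda(q)$ and reports the matches it sees. It pays one unit per list and one per scanned record.

**Proof of Theorem 1.4.** Let $\delta=10^{-5}$. Suppose such a structure satisfies items 2–4 of Hypothesis 1.3 for an admissible triple with large $k$. We show that a scanned list and the query then determine most bits of a reported record, which is impossible.

By Markov's inequality, we can fix the random choices so that both costs grow by a factor of at most $8$ and a quarter of the matches are still reported in expectation. Below, $w$ denotes quantities of the form $\delta k+O(1)$.

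Let $m_j$ be the probability that a random record lies in $A_j$, and let $Y_j=\{q:j\in\Lambda(q)\}$. Each record matches $\ell^{k/2}=\pi(2\ell)^k$ queries. The cost bounds give
$$\sum_jm_j\le2^w,\qquad \sum_jm_j|Y_j|\le2^w\ell^{k/2},\qquad \mathbb E_q|\Lambda(q)|\le2^wN. \tag{8}$$

Choose a uniformly random matching pair $(B,q)$, conditioned on $B\in A_j$ for some $j\in\Lambda(q)$. Let $J$ be the first such $j$. The conditioning event has probability at least $1/4$. So the law of $(B,q)$ is at most $4$ times uniform on matching pairs, and the laws of $B$ and of $q$ are each at most $4$ times uniform. In particular, $\Pr[J=j]\le4m_j$.

Write $\mathbf H$ for entropy. Then $\mathbf H(q\mid B)\ge\frac k2\log\ell-2$. By Jensen's inequality, the three bounds in (8) give
$$\mathbf H(J\mid B)\le w,\qquad \mathbf H(q\mid J)\le\tfrac k2\log\ell+w,\qquad \mathbf H(J\mid q)\le\log N+w .$$
The first of these implies $\mathbf H(q\mid B,J)\ge\frac k2\log\ell-w$.

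For each field $i$, consider three distributions on $\Sigma$:

- $a_i$, the law of $q_i$ given $(J,q_{<i})$;
- $b_i$, the law of $q_i$ given $(B,J,q_{<i})$;
- $e_i$, the uniform law on the literals that $B_i$ accepts.

By the chain rule,
$$\sum_i\mathbb E\,\mathrm{KL}(b_i\|a_i)=\mathbf H(q\mid J)-\mathbf H(q\mid B,J)\le2w,$$
$$\sum_i\mathbb E\,\mathrm{KL}(b_i\|e_i)=\tfrac k2\log\ell-\mathbf H(q\mid B,J)\le w .$$
Pinsker's inequality and Cauchy–Schwarz yield
$$\sum_i\mathbb E\|a_i-e_i\|_1\le(2+\sqrt2)\sqrt{kw}\le4k\sqrt\delta .$$

Knowing $J$ and $q$, guess bit $j$ of field $i$ to be the value $b$ that maximizes $a_i(j,b)$. If field $i$ is a string, each wrong guess contributes at least $1/\ell$ to $\|a_i-e_i\|_1$. So in expectation at most a fraction $8\sqrt\delta$ of the $k\ell/2$ string bits is guessed wrongly. The binary entropy of $8\sqrt\delta$ is less than $0.18$, so the pattern of errors has entropy at most $0.09k\ell$.

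The record $B$ is determined by $q$, $J$, the positions of its string fields, and this pattern. Hence
$$k\ell/2-2\le\mathbf H(B)\le k\log(2\ell)+(\log N+w)+k+0.09k\ell .$$
Since $\log N\le k\ell/3$ and $\ell\ge\log k$, the right side is at most $(0.43+o(1))k\ell$. This is a contradiction. ∎

## B Table

| Reference | Maintains | Ratio | Update time |
|---|---|---|---|
| [Sol16] | matching | $2$ | $O(1)$ |
| [BLM20] | matching | $2-\Omega_\delta(1)$ | $O(n^\delta)$ |
| [BS16] | matching | $3/2+\epsilon$ | $O(\sqrt n)$ |
| [Liu24] | matching | $1+\epsilon$ | $n/2^{\Omega(\sqrt{\log n})}$ |
| [Beh23, BKSW23] | size | $1.71$ | $\mathrm{polylog}(n)$ |
| [BKS23] | size | $1+\epsilon$ | $n^{1-\Omega_\epsilon(1)}$ |
| **Theorem 1.2** (conditional) | matching | any $2-\epsilon$ | not $O(n^{1/(\log\log n)^{1+\gamma}})$ |

*Table 1: Fully dynamic matching in bipartite graphs, for constant $\epsilon$, $\gamma$ and $\delta$.*
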